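# Mapping class groups have infinite Burnside quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of a surface of finite type and positive complexity has an infinite quotient of finite exponent. This answers a question of N. V. Ivanov, which was open in genus at least 3. More generally, a finitely generated subgroup of a mapping class group has such a quotient if and only if it is not virtually abelian.

## 1. Introduction

Let $S$ be a connected oriented surface of genus $g$ with $p$ punctures and complexity $\xi(S)=3g-3+p\ge 1$. Let $\Gamma(m)\le \mathrm{Mod}(S)$ be the finite-index subgroup that fixes each puncture and acts trivially on $H_1(S;\mathbb Z/m)$. For a group $G$, let $G^n$ be the subgroup generated by all $n$-th powers.

Ivanov [I06] asked whether $\mathrm{Mod}(S)^D$ has infinite index for sufficiently large $D$. A divisibility condition is needed: for closed surfaces of genus $g\ge3$, Funar [F] showed that the quotient is trivial unless $4g+2$ divides $D$. So the question is whether $\mathrm{Mod}(S)$ has any infinite quotient of finite exponent.

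**Previous results.**

* The answer is yes in genus 1 (Newman [N]) and genus 2 (Funar [F]). These groups virtually surject onto non-abelian free groups.
* Coulon [C16, C18] constructed infinite *partially* periodic quotients. Every reducible subgroup embeds in them, so they are not torsion groups.
* Quotients by large powers of Dehn twists are well understood [D, DHS, BHMS]. They also contain elements of infinite order.
* Behrstock, Hagen, Martin and Sisto [BHMS] produced non-elementary hyperbolic quotients of $\mathrm{Mod}(S)$, assuming that certain hyperbolic groups are residually finite. Together with [IO], this gives a conditional positive answer. To my knowledge the assumption is unproved, and hyperbolic groups that are not residually finite have now been announced [OAI, ST].

I know of no earlier unconditional result in genus at least 3.

**Theorem A.** There is $n_0=n_0(S)$ such that $\Gamma(m)/\Gamma(m)^n$ is infinite for every odd $n\ge n_0$ and every divisor $m\ge3$ of $n$. Consequently, there is $D_0$ such that $\mathrm{Mod}(S)/\mathrm{Mod}(S)^D$ is infinite for every multiple $D$ of $D_0$.

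**Theorem B.** Let $\Lambda\le\mathrm{Mod}(S)$ be non-abelian. There is $n_0=n_0(\Lambda)$ with the following property. If $n\ge n_0$ is odd and $\Lambda\le\Gamma(m)$ for some divisor $m\ge3$ of $n$, then $\Lambda/\Lambda^n$ contains an infinite 2-generator subgroup.

**Corollary C.** A finitely generated subgroup of $\mathrm{Mod}(S)$ has an infinite quotient of finite exponent if and only if it is not virtually abelian. The Torelli group of a closed surface of genus at least 2 has an infinite quotient of exponent $n$ for every sufficiently large odd $n$.

We do not compute $n_0$ or $D_0$.

**Method.** We use the main idea of Coulon and Gruber [CG]. They first impose some relations and show that the resulting group acts on a hyperbolic space with hyperbolicity and acylindricity constants independent of those relations. Only then do they kill $n$-th powers, and the critical exponent depends on these constants alone.

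Here the first relations are the Burnside relations of all proper subsurfaces. They depend on $n$, and uniformity allows us to use the same $n$ on the whole surface.

Filling subsurfaces in order of complexity comes from [BHMS], and lifting by bending comes from [DHS]. To obtain uniformity, we prove a normal form theorem in an ultrapower and then apply Gromov's local-to-global principle. The normal forms are modelled on graph products. Related words appear in [DKN].

## 2. Periodic quotients

An action is *$(d,L,M)$-acylindrical* if, for any two points at distance at least $L$, at most $M$ elements move both by at most $d$. A subgroup is *lineal* if its limit set has exactly two points. An element is *$\lambda$-small* if it moves some point by at most $\lambda$.

**Proposition 2.1.** For all $\delta,L,M,\lambda>0$ there is $n_1$ such that the following holds for odd $n\ge n_1$. Let $H$ act non-elementarily and $(100\delta,L,M)$-acylindrically on a $\delta$-hyperbolic geodesic space $X$. Assume that every elliptic element fixes a point and has order dividing $n$, and that every lineal subgroup is cyclic.

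**(a)** $H/H^n$ is infinite, and $H^n$ contains no non-trivial $\lambda$-small element.

**(b)** If $f$ is elliptic and $f'\in fH^n$ is $\lambda$-small, then $f'$ is conjugate to $f$ by an element of $H^n$.

**(c)** If $g_1$ is loxodromic, $[g_1,g_2]\ne1$, and $g_1$ and $[g_1,g_2]$ are $\lambda$-small, then $\langle g_1,g_2\rangle$ has infinite image in $H/H^n$.

**(d)** Let $1\to C\to\tilde H\to H\to1$ be a central extension with $C$ finite. If every lift of an elliptic element has order dividing $n$, then $\tilde H^n\cap C=1$.

Part (a) is [CG, Proposition 4.1]. For the other parts we use the following facts about its construction. They come from [CG, §4] and [C16, §5 and Proposition 6.1]; see also [C14, §6]. The constants $\delta_1$, $\varepsilon\ge500\delta_1$ and $\rho\ge10^4\varepsilon$ are universal.

**(C1)** The group $H/H^n$ is the direct limit of $H=H_0\to H_1\to\cdots$, where $H_i$ acts on a length space $X_i$. The space $X_0$ is a rescaled copy of $X$ in which $\lambda$-small elements become $\varepsilon$-small.

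The kernel $K_i$ of $H_i\to H_{i+1}$ is generated by the $h^n$, where $h$ ranges over a conjugation-invariant set $P_i$ of primitive loxodromic elements. Attaching cones of radius $\rho$ to their cylinders $Y_h\subseteq X_i$ gives a space $\dot X_i$. The quotient $\bar X_i=\dot X_i/K_i$ is $\delta_1$-hyperbolic, and its apices are at least $2\rho$ apart. The space $X_{i+1}$ is $\bar X_i$ scaled down. Every element of $H$ becomes elliptic in some $H_i$.

**(C2)** The family $(\langle h^n\rangle,Y_h)_{h\in P_i}$ satisfies the hypotheses of the small cancellation theorem [C16, Theorem 5.2]. That theorem implies that a non-trivial element of $K_i$ moves every point at distance at least $\rho/2$ from the apices by at least $\rho/20$.

**(C3)** Lineal subgroups of $H_i$ are cyclic. An elliptic subgroup of $H_{i+1}$ either fixes an apex or is the isomorphic image of an elliptic subgroup of $H_i$. The stabiliser of an apex is cyclic, generated by the image of some $h\in P_i$. Its non-trivial elements are rotations and fix no point of the image of $X_i$.

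*Proof of (b).* By (a) we may assume that $f\notin H^n$. The images of $f$ and $f'$ agree in some $H_j$. By descending induction, it suffices to treat one step. So suppose that $f\in H_i\setminus K_i$ fixes $x\in X_i$ and that $f'\in fK_i$ moves $y\in X_i$ by at most $\varepsilon$. We show that they are conjugate under $K_i$.

Their common image $\bar f$ fixes no apex, by (C3). Choose a path $\sigma$ in $\dot X_i$ from $x$ to some $\kappa^{-1}y$, with $\kappa\in K_i$, of length at most $d(\bar x,\bar y)+\delta_1$. By hyperbolicity, $\bar f$ moves each point of the projected path by at most $2\varepsilon$. Hence this path stays at distance at least $\rho/2$ from the apices.

By (C2), each value of $d(\sigma(t),f\sigma(t))$ is either at most $3\varepsilon$ or at least $\rho/20-3\varepsilon$. This function is continuous and starts at $0$, so it stays at most $3\varepsilon$. Thus $f'^{-1}\kappa f\kappa^{-1}\in K_i$ moves $y$ by at most $4\varepsilon$. It is trivial by (C2).

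*Proof of (c).* If the image is finite, then the image in some $H_j$ is already finite, hence elliptic. It is non-abelian by (a). Applying (C3) repeatedly shows that it is the image of an elliptic subgroup of $H$. Then $g_1$ is elliptic by (b), a contradiction.

*Proof of (d).* The hypothesis gives $C^n=1$. Put $\tilde H_0=\tilde H$. Suppose that $\tilde H_i$ is a central extension of $H_i$ by $C$, acting on $X_i$ through $H_i$.

For $h\in P_i$, the element $\tilde h^n$ does not depend on the lift $\tilde h$. It is central in the preimage of $\mathrm{Stab}(Y_h)=\langle h\rangle$. So $(\langle\tilde h^n\rangle,Y_h)_{h\in P_i}$ is an invariant family for $\tilde H_i$, with the same small cancellation parameters as in (C2).

By the small cancellation theorem, no non-trivial element of $\tilde K_i=\langle\tilde h^n:h\in P_i\rangle$ fixes a point of $X_i$. Hence $\tilde K_i\cap C=1$. Put $\tilde H_{i+1}=\tilde H_i/\tilde K_i$.

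The direct limit is a central extension of $H/H^n$ by $C$. By (C1) and (C3), each element of $H/H^n$ comes from an elliptic element of $H$ or from a power of some $h\in P_i$. So the limit has exponent dividing $n$, and $C$ embeds in it. ∎

## 3. Setting up the induction

### Subsurfaces

A *domain* is either an annulus about an essential curve, with $\xi=0$, or a component with $\xi\ge1$ of the complement of a possibly empty multicurve. Inclusion and disjointness are taken up to isotopy. Proper inclusion lowers $\xi$.

We write $\partial U$ for the set of boundary curves of $U$, or for the core if $U$ is an annulus. Annuli about curves of $\partial U$ are *peripheral* in $U$. They are both contained in $U$ and disjoint from it. A curve *cuts* $U$ if it cannot be isotoped off $U$. Two domains *overlap* if they are neither nested nor disjoint. In that case the boundary of each cuts the other.

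Let $G_U\le\mathrm{Mod}(S)$ be generated by the Dehn twists about curves in $U$, including those in $\partial U$. Let $C_U$ be the central subgroup generated by the twists about $\partial U$. Let $\mathcal C(U)$ be the curve graph, with the usual conventions for $\xi\le1$. For non-annular $U$, a *curve of $U$* is a vertex of $\mathcal C(U)$.

We use the following standard facts [MM1, MM2, Bo].

**(S1)** For non-annular $U$, the graph $\mathcal C(U)$ is hyperbolic. The group $G_U/C_U$ acts on it acylindrically, with finitely many orbits of edges. Pseudo-Anosov elements have stable translation length bounded below by a positive constant. Curves at distance at least 3 fill $U$. For an annulus, the orbit maps $G_U\to\mathcal C(U)$ are quasi-isometries with uniform constants.

**(S2)** A curve $a$ cutting $Z$ has a subsurface projection $\pi_Z(a)\subseteq\mathcal C(Z)$. If $a$ and $b$ cut $Z$, then $d_Z(a,b)=\operatorname{diam}(\pi_Z(a)\cup\pi_Z(b))$ is bounded in terms of the intersection number $i(a,b)$, independently of $Z$.

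Fix a finite set $\mu$ of curves that fills $S$. For mapping classes $x,y$, put $d_Z(x,y)=d_Z(x\mu,y\mu)$. Define $d_Z(x,a)$ for a curve $a$ in the same way.

**Lemma 3.1.** Given $U$, the numbers $d_Z(1,h)$ with $h\in G_U$ and $Z\not\subseteq U$ are uniformly bounded.

*Proof.* If some $c\in\partial U$ cuts $Z$, use $hc=c$ and (S2). Otherwise $Z$ is disjoint from $U$ and not peripheral in it. If $Z$ is non-annular, $h$ acts trivially on $\mathcal C(Z)$. If $Z$ is an annulus, $h$ fixes a curve cutting $Z$ and commutes with the cobounded action of $G_Z$. So it moves every point of $\mathcal C(Z)$ by a bounded amount. ∎

### The relations

Let $n$ be odd, let $m\ge3$ divide $n$, and put $\Gamma=\Gamma(m)$.

If $g\in\Gamma$ preserves a non-annular domain $U$, then $g=g_Ug_0$ with $g_U\in G_U$ and $g_0$ supported off $U$. The factor $g_U$ is unique modulo $C_U$. Let $E_U$ be the group of all such factors. It is normal in $G_U$ and contains $C_U$ and $\Gamma\cap G_U$. In particular $E_S=\Gamma$. For an annulus, put $E_U=G_U$.

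Elements of $\Gamma$ are pure [I92]. This gives the following.

**(S3)** Let $U$ be non-annular and $f\in E_U$.

* If a non-zero power of $f$ fixes a curve or a domain in $U$, then so does $f$.
* If $f$ preserves a non-annular $V\subseteq U$, its factor on $V$ lies in $E_V$.
* Either $f$ is pseudo-Anosov on $U$, or it fixes a curve of $U$.
* If $f$ fixes a curve $a$ of $U$, then it is a product of elements of groups $E_V$, for pairwise disjoint domains $V\subsetneq U$ not cut by $a$.
* If $f$ fixes two curves that fill $U$, then $f\in C_U$. Thus $E_U/C_U$ is torsion-free.

Define
$$N_U=\langle E_V^{\,n}:V\subseteq U\rangle,\qquad N_{<U}=\langle N_V:V\subsetneq U\rangle .$$
These families are $\mathrm{Mod}(S)$-equivariant, so both groups are normal in $G_U$.

An element $f\in E_V$ acts trivially on the image of $H_1(V;\mathbb Z/m)$ in $H_1(S;\mathbb Z/m)$, and $f-1$ takes values in that image. Hence $(f-1)^2=0$ and $f^m\in\Gamma$. It follows that $N_U\le\Gamma\cap G_U\le E_U$.

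### Ultraproducts

Fix a sequence of such pairs $(m_k,n_k)$ with $n_k\to\infty$, and a non-principal ultrafilter $\omega$. "Almost all $k$" refers to $\omega$. The groups $E_U$, $N_U$ and $N_{<U}$ now depend on $k$.

Boldface denotes ultraproducts, as in $\mathbf G_U,\mathbf C_U,\mathbf E_U,\mathbf N_U$. From now on, curves and domains may be sequences modulo $\omega$. Constant sequences are called *standard*. Distances are $\omega$-limits and take values in $[0,\infty]$.

For a standard domain $U$, let
$$\mathcal G_U=\{h\in\mathbf G_U:d_U(1,h)<\infty\}.$$
If $U$ is an annulus, then $\mathcal G_U=G_U$.

If $U$ is non-annular, choose a finite set $\mathcal U$ of proper subdomains that meets every $G_U$-orbit, and such that $T=\bigsqcup_{V\in\mathcal U}G_V$ generates $G_U$. Each $G_V$ fixes a curve of $U$, and curve stabilisers are bounded in the $T$-metric. So the orbit map $\mathrm{Cay}(G_U,T)\to\mathcal C(U)$ is a quasi-isometry. Hence $\mathcal G_U$ is generated by the groups $\mathbf G_V$ with $V\in\mathcal U$.

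Let $\mathcal N_U$ be the normal closure in $\mathcal G_U$ of the groups $\mathbf N_V$, for standard $V\subsetneq U$. Its elements are *finite* products of conjugates.

We prove the following two statements for standard $U$, by induction on $\xi(U)$.

**(Deep$_U$)** $\mathbf N_U\cap\mathcal G_U=\mathcal N_U$.

**(Fix$_U$)** Let $U$ be non-annular, and let $a,b$ be curves of $U$ with $d_U(a,\mathbf N_Ub)=\infty$. Suppose that $f\in\mathbf E_U$ fixes $a$, and that $d_U(b,f\gamma b)<\infty$ for some $\gamma\in\mathbf N_U$. Then $f\in\mathbf N_U\mathbf C_U$.

For annuli, (Deep) holds because $n_k\to\infty$.

**In Sections 4–7 we fix a standard non-annular domain $\Sigma$ and assume both statements for its proper subdomains.** We drop the subscript $\Sigma$, writing $G,C,E,N_<,\mathcal G,\mathcal N$, and put $\mathcal E=\mathbf E\cap\mathcal G$. All domains lie in $\Sigma$.

We write $|\cdot|$ for word length with respect to the groups $\mathbf G_V$, $V\in\mathcal U$. A bar denotes the image modulo $\mathcal N$. The subgroup $\mathbf C$ is central and bounded in $\mathcal G$.

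For a standard curve $a$ of $\Sigma$, let $\mathrm{St}(a)$ be the product of the groups $G_V$, where $V$ ranges over the complementary domains of $a$ in $\Sigma$ and the annuli about $a$ and $\partial\Sigma$. It has finite index in the stabiliser of $a$ in $G$, and contains the stabiliser of $a$ in $E$.

## 4. Normal forms

A *word* is an expression $w=h_1\cdots h_rs$. Here $s\in G$ is standard, and each *letter* $h_i\in\mathbf G_{U_i}$ comes with a standard *label* $U_i\subsetneq\Sigma$. The *value* of $w$ is the product in $\mathcal G$. Put $x_i=h_1\cdots h_i$.

* The *locations* of $w$ are the domains $Z_i=x_{i-1}U_i=x_iU_i$.
* The *weight* of $w$ lists the number of labels of each complexity, highest complexity first. Weights are well-ordered lexicographically.
* A *bend* of $w$ replaces each $h_i$ by an element of $\mathbf N_{U_i}h_i$. The set of values of all bends is denoted $B(w)$. If $w$ has value $y$, then $B(w)=\mathbf N_{Z_1}\cdots\mathbf N_{Z_r}\,y\subseteq\mathcal Ny$.
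* A letter $h_i$ is *short* if it lies in $\mathcal G_{U_i}$.
* A pair $i<j$ is *mergeable* if $U_i$ and $U_j$ are nested, and the smaller one is disjoint from $U_l$ for all $i<l<j$.
* A word is *tight* if it has no short letter and no mergeable pair. It is *reduced* if all its bends are tight.

We also allow standard factors between letters. They are moved to the right by conjugating the later letters and translating their labels. This preserves the value, the locations, the weight and $B(w)$.

By (S2) and Lemma 3.1, we have the following for every domain $Z$.

**(4.1)** The distance $d_Z(x_{i-1},x_i)$ is finite unless $Z\subseteq Z_i$. The distance $d_Z(x,xs)$ is finite for standard $s$. If $\partial Z_i$ cuts $Z$, its projection is at finite distance from those of $x_{i-1}$ and $x_i$.

In particular, if $w$ has value $y$ and $d_Z(1,y)=\infty$, then $Z$ lies in a location of $w$.

**Lemma 4.1.** Let $w$ be tight, with value $y$.

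1. No two locations are nested, and $d_{Z_i}(1,x_{i-1})$ and $d_{Z_i}(x_i,y)$ are finite.
2. The locations are exactly the maximal domains $Z$ with $d_Z(1,y)=\infty$.
3. If $Z_i$ and $Z_j$ overlap, then $i<j$ if and only if $d_{Z_j}(1,\partial Z_i)<\infty$.
4. The weight of $w$ and the set $B(w)$ depend only on $y$.

*Proof.* Suppose that $Z_i,Z_j$ are nested, with $j-i>0$ minimal. Let $Z$ be the smaller one. For $i<l<j$, minimality and (4.1) give $d_{Z_l}(x_i,x_{j-1})=\infty$.

If $Z_l$ were not disjoint from $Z$, it would overlap both $Z_i$ and $Z_j$. Since $\partial Z_i$ and $\partial Z_j$ are disjoint, (4.1) would then make that distance finite. So $Z_l$ is disjoint from $Z$, and $x_lx_{l-1}^{-1}\in\mathbf G_{Z_l}$ fixes $Z$.

Hence $x_l^{-1}Z$ is the same domain for all $i\le l<j$. It is the smaller of $U_i,U_j$, and it is disjoint from the labels between them. Thus $(i,j)$ is mergeable, a contradiction.

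Statements 1–3 now follow from (4.1). They show that $y$ determines the locations and the order of each overlapping pair. Groups supported on disjoint domains commute, so statement 4 follows. ∎

**Lemma 4.2.** If $w$ is not tight, there is a word $v$ with the same value, smaller weight, and $B(v)\subseteq B(w)$. If $w$ has a mergeable pair, we can arrange that $B(v)=B(w)$.

*Proof.* Given a mergeable pair, commute the letter with the smaller label past the intervening letters and absorb it into the other. Given a short letter $h_i$, *refine* it: replace it by a word whose labels are properly contained in $U_i$. ∎

Thus every $y\in\mathcal G$ is the value of a tight word. Call its weight $\mathrm{wt}(y)$. The tight words for $y$ are exactly those of least weight. Lemma 4.1(4) gives:

**(4.2)** If $v$ and $w$ have weight at most $\mathrm{wt}(y)$ and $y\in B(v)\cap B(w)$, then $B(v)=B(w)$.

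A *chain* from $y$ to $y'$ consists of elements $y=y_0,\dots,y_t=y'$ and words $w_1,\dots,w_t$ with $y_{i-1},y_i\in B(w_i)$.

**Lemma 4.3.** If $y'\in\mathcal Ny$ and $\mathrm{wt}(y),\mathrm{wt}(y')\le\alpha$, then there is a chain from $y$ to $y'$ whose words have weight at most $\alpha$.

*Proof.* Write $y'y^{-1}$ as a finite product of conjugates of elements of groups $\mathbf N_U$. Spelling out the conjugators and $y$ gives a word $v$ with $y,y'\in B(v)$. So chains exist.

Choose a chain that minimises the largest weight $\beta$, and then the number of words of weight $\beta$. Suppose that $\beta>\alpha$. Let $w_l$ be the first word of weight $\beta$, so that $\mathrm{wt}(y_{l-1})<\beta$.

If $\mathrm{wt}(y_l)=\beta$, then $l<t$ and $B(w_l)=B(w_{l+1})$ by (4.2). We could then delete $w_l$. So $\mathrm{wt}(y_l)<\beta$. Thus $y_{l-1}$ and $y_l$ are values of non-tight bends $p$ and $p'$ of $w_l$. We reach a contradiction by joining them through words of weight less than $\beta$.

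If $w_l$ has a mergeable pair, use Lemma 4.2. Otherwise $p$ has a short $i$-th letter and $p'$ has a short $j$-th letter.

Suppose that $i\ne j$. Let $p''$ be a bend having the $i$-th letter of $p$ and the $j$-th letter of $p'$. Refining the $i$-th letter joins the values of $p$ and $p''$ at lower weight. Refining the $j$-th letter joins the values of $p''$ and $p'$.

Suppose that $i=j$, and let $h,h'$ be the two short letters, with label $U$. By (Deep$_U$), we have $h'h^{-1}\in\mathcal N_U$. As in the first paragraph, there is a word $v$ with labels properly contained in $U$ and with $h,h'\in B(v)$. Substitute $v$ for the $i$-th letter of $w_l$. ∎

**Theorem 4.4.** Every coset of $\mathcal N$ contains the value of a reduced word. If $w$ is reduced with value $y$, and $v$ is any word with value in $\mathcal Ny$, then $y\in B(v)$.

*Proof.* Starting from any word $v$, repeated bending and Lemma 4.2 give a reduced word $v'$ with $B(v')\subseteq B(v)$. It remains to prove that $B(v')=B(w)$.

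By symmetry, assume that the weight $\alpha$ of $w$ is at least that of $v'$. Every element of $B(w)$ has weight $\alpha$. Join the two values by a chain as in Lemma 4.3. Applying (4.2) successively gives $B(w)=B(w_1)=\dots=B(w_t)=B(v')$. ∎

**Corollary 4.5.**

1. Every word with value in $\mathcal N$ has a bend with value $1$.
2. If $y$ is the value of a reduced word, then $|\bar y|=|y|$.
3. For such $y$ and standard curves $a,b$ of $\Sigma$, we have $d_\Sigma(a,\mathcal Nyb)=d_\Sigma(a,yb)$.

*Proof.* The empty word is reduced, and bending preserves labels. This gives 1 and 2.

For 3, take $y'\in\mathcal Ny$ and a path of length $\ell$ from $a$ to $y'b$. Each $\mathrm{St}(c)$ has finitely many orbits of neighbours of $c$. So we can write
$$y'=g_0\cdots g_\ell s,\qquad g_i\in\mathbf{St}(a_i),$$
where $s$ is standard and $a=a_0,\dots,a_\ell=sb$ is a standard path. Theorem 4.4 gives $y=g_0'\cdots g_\ell's$ with $g_i'\in\mathbf{St}(a_i)$. The curves $g_0'\cdots g_{i-1}'a_i$ form a path of length $\ell$ from $a$ to $yb$. ∎

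## 5. From finite products to the whole normal closure

We use the local-to-global theorem of Gromov and Papasoglu [P]. The version in [O, Appendix A] applies to any simply connected 2-complex whose faces have bounded length. Applied to minimal diagrams, it gives the following.

**(LG)** For all $\ell,c$ there are $A,c'$ with this property. Consider a possibly infinite presentation whose relators have length at most $\ell$. If every null-homotopic word of area at most $A$ has area at most $c$ times its length, then every null-homotopic word has area at most $c'$ times its length.

Let $X_k=\mathcal C(\Sigma)/N_<$.

**Proposition 5.1.** We have $\mathbf N_<\cap\mathcal G=\mathcal N$. Moreover, there is $\delta>0$ such that $X_k$ is $\delta$-hyperbolic for almost all $k$.

*Proof.* The graph $\mathrm{Cay}(G,T)$ is hyperbolic. So for some $\ell\ge3$, the relations of length at most $\ell$ present $G$, with area at most $c_0$ times length. Add the elements of $N_U$, $U\in\mathcal U$, as relators of length one. This presents $G/N_<$.

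Put $c=c_0+2$, and let $A$ be given by (LG). Suppose that the hypothesis of (LG) fails for almost all $k$. The offending words $w_k$ have area at most $A$ and length less than $A/c$.

By van Kampen's lemma, $w_k$ is a product of boundedly many conjugates of relators, with conjugators of bounded length. So $(w_k)$ defines a word with value in $\mathcal N$. By Corollary 4.5(1), it has a bend with value $1$. Bending costs at most two relators per letter. Hence $w_k$ has area at most $c$ times its length for almost all $k$, a contradiction.

These presentations therefore satisfy a uniform linear isoperimetric inequality. Words of bounded length representing elements of $N_<$ have bounded area, which proves the first assertion. The Cayley graphs of $G/N_<$ are uniformly hyperbolic [BH, III.H.2.9], and they are uniformly quasi-isometric to the graphs $X_k$. ∎

## 6. Uniform acylindricity

A *finite curve* is a curve of $\Sigma$ at finite distance from the standard curves. Equivalently, it has the form $yb_0$ with $y\in\mathcal G$ and $b_0$ standard.

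**Proposition 6.1.** Let $a,b$ be finite curves with $d_\Sigma(a,\mathcal Nb)\ge3$. If $f\in\mathcal E$ preserves $\mathcal Na$ and $\mathcal Nb$, then $f\in\mathcal N\mathbf C$.

*Proof.* After conjugating, $a$ is standard and $b=yb_0$ with $b_0$ standard. Choose a counterexample with $\mathrm{wt}(y)$ minimal, and let $w=h_1\cdots h_rs$ be a tight word for $y$. By minimality, $w$ is reduced.

*Step 1: every location is cut by both $a$ and $b$.* Put $z=x_jx_{j-1}^{-1}\in\mathbf G_{Z_j}$. Then $z^{-1}y$ is the value of $w$ with its $j$-th letter deleted. If $b$ does not cut $Z_j$, then $z^{-1}yb_0=b$. If $a$ does not cut $Z_j$, then $(z^{-1}fz,a,z^{-1}b)$ is a counterexample. Both conclusions contradict minimality.

The same argument applies to every bend of $w$.

*Step 2: lifting $f$.* Multiplying by an element of $\mathcal N$, assume that $f\in\mathbf{St}(a)$. There is also $e\in\mathbf{St}(b_0)$ with $fye^{-1}\in\mathcal Ny$. Spell $f$ and $e^{-1}$ using the factors of these two groups, and apply Theorem 4.4 to $fwe^{-1}$. We obtain $f_1\in\mathcal Nf$ and a bend $w'$ of $w$, with value $y'$, such that
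$$f_1a=a,\qquad f_1b'=b,\qquad\text{where } b'=y'b_0.$$
If $r=0$, then $b'=b$, and (S3) gives $f_1\in\mathbf C$. So $r\ge1$.

*Step 3: $f_1$ preserves $U=U_1$.* By Step 1 and Lemma 4.1, the locations of $w$ are the maximal domains $Z$ that are cut by $a$ and $b$ and satisfy $d_Z(a,b)=\infty$. The order of overlapping locations is determined by $a$. The same holds for $w'$ and $(a,b')$.

Call a location *initial* if it is disjoint from all earlier locations. Then $f_1$ maps the initial locations of $w'$ onto those of $w$. For both words, the initial locations are exactly the labels that are disjoint from all earlier labels. So $f_1$ permutes this finite set, and it fixes $U$ by (S3).

*Step 4: $f$ commutes with $\mathbf G_U$ modulo $\mathcal N$.* This is immediate if $U$ is an annulus. Otherwise write $f_1=f_Uf_0$, with $f_U\in\mathbf E_U$ and $f_0$ supported off $U$.

The element $f_U$ permutes the finite set $\pi_U(a)$, so it fixes a curve $a_U\in\pi_U(a)$. Put $b_U=h_1a_U$. Since $w$ is reduced, $d_U(a_U,\mathbf N_Ub_U)=\infty$.

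Let $\gamma h_1$ be the first letter of $w'$. By Lemma 4.1(1), both $d_U(b,b_U)$ and $d_U(b',\gamma b_U)$ are finite. Hence $d_U(b_U,f_U\gamma b_U)<\infty$. By (Fix$_U$), we get $f_U\in\mathbf N_U\mathbf C_U$, which proves the claim.

*Step 5: a smaller counterexample.* The distance $d_U(a,h_1^{-1}b)$ is finite. Choose a standard $s_1\in G_U$ so that $d_U(a,b_2)$ is large, where $b_2=s_1h_1^{-1}b$. By (S2), we can ensure that every path of length at most 2 from $a$ to $b_2$ has a middle vertex not cutting $U$.

Such a vertex would be fixed by $h_1s_1^{-1}$, giving $d_\Sigma(a,b)\le2$. So $d_\Sigma(a,b_2)\ge3$.

The word $s_1h_2\cdots h_rs$ is reduced and has smaller weight than $w$. Corollary 4.5(3) gives $d_\Sigma(a,\mathcal Nb_2)\ge3$. By Step 4, $f$ preserves $\mathcal Nb_2$. This contradicts minimality. ∎

**Proposition 6.2.** If $f\in\mathcal E$ and $|\bar f^{\,t}|$ is bounded for $t\in\mathbb N$, then $f$ preserves $\mathcal Na$ for some finite curve $a$.

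*Proof.* Choose a word $w=h_1\cdots h_rs$ of least weight whose value $g$ is conjugate in $\mathcal G$ to an element of $f\mathcal N\mathbf C$. This word is reduced and has no label peripheral in $\Sigma$. It suffices to show that $g$ fixes a finite curve.

If $r\ge1$, extend the letters and labels to all integer indices by
$$h_{i+r}=sh_is^{-1},\qquad U_{i+r}=sU_i.$$
Shifting the indices replaces $g$ by a conjugate.

*Case 1: this sequence has a mergeable pair $(i,j)$.* Suppose first that $j-i=tr$. Then $U_i=U_j$, and this domain is disjoint from the labels between them. So $g^tZ_i=Z_j=Z_i$. By (S3), $g$ fixes a curve of $\Sigma$ in $\partial Z_i$, as required.

Now suppose that $i\not\equiv j\pmod r$, and say $U_j\subseteq U_i$; the other case is symmetric. If $j>i+1$, interchange the commuting letters at positions $j-1$ and $j$, and do the same in every period. This preserves the weight and the conjugacy class. The two chosen letters move closer together, and no new letter comes between them.

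Repeating this makes the two letters adjacent. Merging them then lowers the weight, a contradiction.

*Case 2: there is no mergeable pair.* Every power of $w$ is then reduced. So $|g^t|=|\bar g^{\,t}|$ is bounded. By (S1), $g_k$ is not pseudo-Anosov for almost all $k$. Hence $g$ fixes a curve $a$ of $\Sigma$.

If $g\in\mathbf C$, we are done. Otherwise the powers of $g$ are distinct modulo $\mathbf C$. They all fix $a$ and move a standard curve by a bounded amount. Acylindricity of $G/C$ forces $a$ to be finite. ∎

**Proposition 6.3.** For every $d$ there is $R$ such that, if $y\in\mathcal G$ and $|\bar y|\ge R$, then the set
$$\Omega=\{\bar u\in\bar{\mathcal E}:\ |\bar u|\le d,\ |\bar y^{-1}\bar u\bar y|\le d\}$$
is finite modulo $\bar{\mathbf C}$.

*Proof.* We may assume that $y$ is the value of a reduced word. Delete the letters with peripheral labels. This does not change $\Omega$, and it changes $|y|$ by a bounded amount. Write the word as
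$$w=s_0h_1s_1\cdots h_rs_r,$$
with standard $s_i$ and labels $U_i\in\mathcal U$. Put $p_0=1$, $p_i=s_0h_1\cdots s_{i-1}h_i$ and $q_i=p_is_i$. The locations are $Z_i=p_iU_i$.

The quasi-isometry with $\mathcal C(\Sigma)$ gives a constant $c$ with the following property.

**(6.1)** If $U,U'\in\mathcal U$, and $xU$ and $x'U'$ contain a common non-peripheral domain, then $|x^{-1}x'|\le c$.

By (4.1), each $Z_i$ lies in a location of any geodesic word for $y$. So all $p_i$ and $q_i$ lie within $c+1$ of a geodesic $[1,y]$. The same is true for bends of $w$.

Let $\bar u\in\Omega$. Theorem 4.4 gives an equation
$$y=u\,y'\,v,$$
where $u$ lifts $\bar u$, we have $|u|,|v|\le d$, and $y'$ is the value of a bend $w'$ of $w$. Use primes for the data of $w'$.

Prefixes of reduced words are reduced, so $|p_i'|=|p_i|=|\bar p_i|$ and $|q_i'|=|q_i|$. The geodesics $[1,y]$ and $u[1,y']$ have endpoints within $d$ of each other. Hyperbolicity therefore gives $d'$, depending only on $d$ and $\Sigma$, such that
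$$|p_i^{-1}up_i'|\le d',\qquad |q_i^{-1}uq_i'|\le d'.$$

By (S1), there is $R'$ with this property: for $s\in G$ with $|s|\ge R'$, the elements $t$ with $|t|,|s^{-1}ts|\le d'$ lie in finitely many cosets of $\mathbf C$.

*Case 1: some $|s_i|\ge R'$.* Put $t=p_i^{-1}up_i'$. Then $s_i^{-1}ts_i=q_i^{-1}uq_i'$. So there are finitely many possibilities for $t$ modulo $\mathbf C$. Since $\bar u=\bar p_i\bar t\bar p_i^{-1}$, we are done.

*Case 2: all $|s_i|<R'$.* Successive lengths $|p_i|$ differ by at most $R'+1$. If $R$ is large, we can choose $i$ and $j$, independently of $u$, with
$$d+c<|p_i|<|p_j|<|y|-d-c.$$
We can also make $|p_j|-|p_i|$ so large that curves $a_i\in\partial Z_i$ and $a_j\in\partial Z_j$ of $\Sigma$ satisfy $d_\Sigma(a_i,\mathcal Na_j)\ge3$.

Spell $u$ and $v$ geodesically, and consider the word $uw'v$, which has value $y$. By (6.1), $Z_i$ lies in no location coming from $u$ or $v$. So $Z_i\subseteq uZ_l'$ for some $l$.

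The domain $uZ_l'$ lies in no other location of this word, and its letter is not short. Hence $d_{uZ_l'}(1,y)=\infty$. Maximality of $Z_i$ gives $Z_i=uZ_l'$.

Since $Z_l'\in\mathcal NZ_l$, there are finitely many possibilities for $u^{-1}\mathcal Na_i$. The same holds for $u^{-1}\mathcal Na_j$. By Proposition 6.1, these two classes determine $\bar u$ modulo $\bar{\mathbf C}$. ∎

We now return to the groups $H_k=E/N_<C$, acting on $X_k$.

**Corollary 6.4.** Each of the following holds for almost all $k$, with constants independent of $k$.

1. The action is $(100\delta,L,M)$-acylindrical, for some integers $L,M$.
2. Given $d$, there is $R_1$ such that an element whose powers all move a vertex $x$ by at most $d$ fixes a vertex within $R_1$ of $x$.
3. Given $d$, there is $R_2$ such that, if $f\ne1$ fixes a vertex $a$ and moves a vertex $b$ by at most $d$, then $d(a,b)\le R_2$.
4. Given independent pseudo-Anosov elements $g_1,g_2\in G$, suitable fixed powers freely generate a subgroup of $G/N_<C$ whose orbit map to $X_k$ is a quasi-isometric embedding.
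5. The action satisfies the hypotheses of Proposition 2.1 with $n=n_k$. The central extension $\tilde H_k=E/N_<$ satisfies the hypothesis of part (d).

*Proof.* The group $G$ has finitely many orbits of curves and normalises $E$. So a sequence of bounded configurations in the $X_k$ can be translated to consist of images of finite curves. By Proposition 5.1, relations modulo $N_<$ between elements of bounded length become relations modulo $\mathcal N$.

(1) An isometry that moves two points by at most $100\delta$ moves the geodesic between them by a bounded amount. So it suffices to bound the number of elements that move, by a bounded amount, two vertices at one fixed large distance. If these numbers tended to infinity along $\omega$, the ultraproduct would contradict Proposition 6.3.

(2) Counterexamples with $R_1\to\infty$ along $\omega$ would contradict Proposition 6.2.

(3) Take an integer $R_1$ as in (2) for displacement $100\delta$, and put $R_3=\max(L,R_1+3)$. Suppose that $d(a,b)>R_3+Md$. Let $x$ be the vertex of $[a,b]$ at distance $R_3$ from $a$.

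By hyperbolicity, the elements $1,f,\dots,f^M$ move $x$ by at most $100\delta$. By (1), $f$ has order at most $M$. By (2), it fixes a vertex $a'$ with $3\le d(a,a')\le R_3+R_1$. For almost all $k$, Proposition 6.1 forces $f=1$.

(4) The ping-pong criterion in a $\delta$-hyperbolic space involves only the distances between the five points $a$, $g_1^{\pm t}a$, $g_2^{\pm t}a$. For a standard curve $a$ and large $t$, these distances in $\mathcal C(\Sigma)$ satisfy the criterion. Standard elements are values of reduced words. So Corollary 4.5(3) and Proposition 5.1 show that these distances are unchanged in almost all $X_k$.

(5) The group $H_k$ has finite index in $G/N_<C$, so it is non-elementary by (4).

An elliptic element has an orbit whose diameter is bounded in terms of $\delta$. By (2), it fixes a vertex. Any lift of it to $\tilde H_k$ is therefore represented by some $f\in E$ that fixes a curve of $\Sigma$. By (S3), $f^{n_k}\in N_<$. In particular, $H_k$ has no involutions and the image of $C$ in $\tilde H_k$ is finite.

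A lineal subgroup is virtually cyclic. An element of its maximal finite normal subgroup fixes a vertex and commutes with a loxodromic element. Its fixed set is then unbounded, so it is trivial by (3). As there are no involutions, the lineal subgroup is cyclic. ∎

## 7. Conclusion

The constants $\delta,L,M$ do not depend on $k$, while $n_k\to\infty$. So for every fixed $\lambda$, Proposition 2.1 applies to $H_k$ with exponent $n_k$, for almost all $k$. By definition,
$$\tilde H_k^{\,n_k}=N_\Sigma/N_<,\qquad H_k/H_k^{n_k}=E/N_\Sigma C.$$

**Proof of (Deep$_\Sigma$).** Let $\gamma\in\mathbf N_\Sigma\cap\mathcal G$. The elements $\gamma_k$ are $\lambda$-small for some fixed $\lambda$. Proposition 2.1(a) gives $\gamma_k\in N_<C$, and part (d) then gives $\gamma_k\in N_<$. By Proposition 5.1, $\gamma\in\mathcal N$. The reverse inclusion is immediate.

**Proof of (Fix$_\Sigma$).** Let $f,\gamma,a,b$ be as in the statement, and suppose that $f\notin\mathbf N_\Sigma\mathbf C$. In $H_k$, the element $f_k$ is non-trivial and fixes the image of $a_k$. The element $f_k\gamma_k$ moves the image of $b_k$ by at most some fixed $\lambda$.

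By Proposition 2.1(b), there is $\kappa_k\in N_\Sigma$ such that $f_k$ moves the image of $\kappa_kb_k$ by at most $\lambda$. Corollary 6.4(3) then bounds $d_\Sigma(a_k,N_\Sigma b_k)$, a contradiction.

This completes the induction. In particular, Corollary 6.4 holds for every non-annular domain $\Sigma$.

**Proof of Theorem A.** If the first assertion fails, choose counterexamples $(m_k,n_k)$ with $n_k\to\infty$. Apply the above with $\Sigma=S$. By Proposition 2.1(a), for almost all $k$ the group $H_k/H_k^{n_k}$ is an infinite quotient of $\Gamma(m_k)/\Gamma(m_k)^{n_k}$. This is a contradiction.

Let $e$ be the exponent of the finite group $\mathrm{Mod}(S)/\Gamma(3)$, and let $n\ge n_0$ be an odd multiple of 3. If $D_0=en$ divides $D$, then $\mathrm{Mod}(S)^D\le\Gamma(3)^n$, which has infinite index. ∎

**Proof of Theorem B.** Again choose counterexamples $(m_k,n_k)$ with $n_k\to\infty$ and $\Lambda\le\Gamma(m_k)$. By the structure theory of pure subgroups [I92], $\Lambda$ preserves a non-annular domain $\Sigma$ on which two of its elements restrict to independent pseudo-Anosov classes.

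Restriction to $\Sigma$ gives homomorphisms $\Lambda\to H_k$. By Corollary 6.4(4), fixed powers of these two elements map to non-commuting loxodromic elements. They and their commutator are $\lambda$-small for a fixed $\lambda$. By Proposition 2.1(c), they generate an infinite subgroup of $H_k/H_k^{n_k}$ for almost all $k$. Hence they generate an infinite subgroup of $\Lambda/\Lambda^{n_k}$, a contradiction. ∎

**Proof of Corollary C.** A finitely generated virtually abelian torsion group is finite. If $\Lambda$ is not virtually abelian, then $\Lambda_0=\Lambda\cap\Gamma(3)$ is non-abelian. Apply Theorem B to $\Lambda_0$, and use $\Lambda^{en}\le\Lambda_0^n$. For the Torelli group, apply Theorem B with $m=n$. ∎
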